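\documentclass[12pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{rem}[defn]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The ordering theorem for log-gases]{The ordering theorem for finite and infinite ergodic states of log-gases on the half-line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Theorem \ref{ordering}, our main result, states that the ergodic Gibbs measures of a logarithmic gas on the half-line, finite or infinite, are totally ordered by stochastic domination. Both the inverse temperature $\beta>0$ and the background measure are arbitrary. An ergodic measure is therefore determined by one real number. We also prove that all ergodic measures are number rigid. For $\beta=2$ they are all determinantal, and they are parametrized by the Krein string of the background whenever this string exists. The decomposition measures of infinite Pickrell measures are a special case.
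\end{abstract}

\maketitle

\section{Introduction.}

\subsection{Outline of the main results}

\subsubsection{Pickrell measures and log-gases}
For $s\in\R$, the Pickrell measure \cite{Pickrell} is the projective limit of the suitably normalized measures $\det(1+z^*z)^{-2n-s}dz$ on complex $n\times n$ matrices. It is invariant under $U(\infty)\times U(\infty)$, and almost all its ergodic components are labelled by summable sequences $x_1\ge x_2\ge\dots>0$. Let $\B^{(s)}$ be the decomposition measure in the variables $y_i=4/x_i$. For $s>-1$ it is the Bessel point process \cite{BO,TW}. For $s\le-1$ it is infinite, and it becomes a determinantal probability measure after multiplication by a suitable functional $\Psi_g=\prod_i g(y_i)$ and normalization \cite{Buf-inf}. Bufetov and Qiu \cite{BQ} computed the resulting projection kernel for
\begin{equation}\label{bq-g}
g(y)=\prod_{j=1}^m\frac{y}{y+v_j},\qquad s+m>-1,\quad v_j>0\text{ distinct}.
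\end{equation}
They obtained the process as the limit of the ensembles with density proportional to $\prod_{i<j}|y_i-y_j|^2\prod_i g(y_i)y_i^s$ on $(0,4n^2)^n$.

One may thus view $\B^{(s)}$ as a gas of infinitely many logarithmically repelling particles in the background $y^sdy$. A multiplicative functional changes the background. This leads to a general question: \emph{which measures, finite or infinite, describe a log-gas in a given background, and must they be determinantal when $\beta=2$?}

Many particular processes are known to be log-gases. Following Olshanski's work on the Gamma kernel \cite{Olsh}, Bufetov \cite{Buf-quasi,Buf-rig,Buf-cond} proved quasi-invariance and rigidity, and computed conditional measures, for integrable kernels under regularity assumptions. Bufetov and Shirai \cite{BS} treated a class of de Branges kernels. Dereudre, Hardy, Lebl\'e and Ma\"ida \cite{DHLM} proved the Gibbs property and rigidity of the process $\mathrm{Sine}_\beta$.

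The converse results in the literature concern the classical backgrounds. The conditional measures of the sine and Bessel processes converge to these processes when the exterior configuration has the right growth \cite{KM,MS}. Assiotis \cite{Ass} proved that $\mathrm{Sine}_\beta$ is the only stationary solution of finite energy of its Gibbs equations, and Chabredier and Lebl\'e \cite{CL} derive stationarity for a class of solutions. Bourgade and Huang \cite{BH} characterize $\mathrm{Sine}_\beta$ and $\mathrm{Airy}_\beta$, for rational $\beta$, by loop equations. In this paper the background is an arbitrary measure on the half-line. It may be discrete or singular, and it need not have any symmetry.

\subsubsection{States}
Let $\Omega$ be the space of \emph{configurations} $Y=(y_1\le y_2\le\dots)$, $y_i\in(0,\infty]$, such that
$$\sigma(Y)=\sum_i 1/y_i<\infty .$$
It is a Polish space with the metric $\sum_i|1/y_i-1/y_i'|$. The finite entries are the particles, and $|Y|$ is their number. We write $Y\preceq Y'$ if $y_i\ge y_i'$ for all $i$, that is, if every interval $(0,r]$ contains at least as many particles of $Y'$ as of $Y$. For probability measures, $P\preceq P'$ means that there is a coupling in which $Y\preceq Y'$ almost surely.

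Fix $\beta>0$ and a nonzero Radon measure $\mu$ on $(0,\infty)$, possibly of infinite mass near $0$. For $T=(t_k)\in\Omega$ and $a\in(0,\infty)^n$ put
$$w_T(y)=\prod_k\Big(1-\frac{y}{t_k}\Big)_+^\beta,\qquad W_n(a,T)=\prod_{i<j}(a_j-a_i)_+^\beta\prod_{i=1}^n w_T(a_i).$$
A \emph{damping function} is a Borel function $g:(0,\infty)\to(0,1]$ such that $\int_0^1g\,d\mu<\infty$ and $1-g(y)=O(1/y)$ as $y\to\infty$. For such $g$, the product $\Psi_g$ over the particles is strictly positive on $\Omega$.

\begin{defn}\label{state}
A nonzero Borel measure $\B$ on $\Omega$ is a \emph{state} for the background $\mu$ if $\Psi_g$ is $\B$-integrable for some damping function $g$, and if for every $n\ge1$ the restriction of $\B$ to $\{|Y|\ge n\}$ has the form
\begin{equation}\label{dlr}
W_n(a,T)\,\mu^{\otimes n}(da)\,\rho_n(dT).
\end{equation}
Here $a=(y_1,\dots,y_n)$, $T=(y_{n+1},y_{n+2},\dots)$, and $\rho_n$ is some $\sigma$-finite measure. Let $\cF_n$ be the $\sigma$-algebra generated by $|Y|,y_{n+1},y_{n+2},\dots$. A state is \emph{ergodic} if every set in $\bigcap_n\cF_n$ is null or conull.
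\end{defn}

These are the canonical Dobrushin--Lanford--Ruelle equations of the log-gas. Their usual form prescribes the conditional law in $(0,R]$, given the exterior and the number of interior particles. One passes between the two forms by further conditioning.

If $\Psi_g$ is integrable, we write $\B_g=\Psi_g\B/\int\Psi_g\,d\B$. This is a probability state for the background $g\mu$, and it has the same null sets as $\B$. Conversely, $\Psi_g^{-1}P$ is a state for $\mu$ whenever $P$ is a probability state for $g\mu$. Products of damping functions are damping functions, so any two states can be made finite by the same $g$. By the standard decomposition theorem \cite{Dynkin}, every probability state is a mixture of ergodic probability states.

\subsubsection{Formulation of the main results}

\begin{thm}\label{ordering}
Let $\beta>0$ and $\mu$ be arbitrary, and let $\B,\B'$ be ergodic states. After interchanging them if necessary, we have
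$$\B_g\preceq\B'_g$$
for every damping function $g$ that makes both measures finite.
\end{thm}

We count the particles on the scale $t>0$ by
$$\cN_t(Y)=\sum_i f_t(y_i),\qquad f_t(y)=\log_2\frac{y+2t}{y+t}\in(0,1),$$
and call $\tau(Y)=\limsup_{t\to\infty}\cN_t(Y)/\sqrt t$ the \emph{density} of $Y$. It is constant almost everywhere under an ergodic state.

\begin{cor}\label{one-parameter}
Fix a damping function $g$, and consider the ergodic states for which $\Psi_g$ is integrable, up to constant factors. Such a state is determined by the single number $\int e^{-\sigma}d\B_g$. There is an at most countable set $\mathcal E\subset[0,\infty]$ such that each density outside $\mathcal E$ belongs to at most one of these states.
\end{cor}

A measure is \emph{number rigid} \cite{GP} if the number of particles in any bounded Borel set is, almost everywhere, a Borel function of the configuration outside that set.

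\begin{thm}\label{rigid}
For all $\beta$ and $\mu$, every ergodic state $\B$ is number rigid. Under each of the probability measures $\B_g$ we have $E\cN_t<\infty$ and
\begin{equation}\label{conc}
E\,2^{\pm\beta(\cN_t-E\cN_t)}\le2^\beta,\qquad t>0 .
\end{equation}
\end{thm}

The next theorem shows that the states govern the scaling limits of finite gases, and that there are many of them. Let $P_N[\nu]$ be the $N$-particle ensemble with density proportional to $\prod_{i<j}(y_j-y_i)_+^\beta$ with respect to $\nu^{\otimes N}$, and let $E_N[\nu]$ be its expectation. The left endpoint $1$ below can be changed by a translation.

\begin{thm}\label{limits}
Assume that $\supp\mu\subset[1,\infty)$, that $\sum_{y\in\supp\mu}1/y=\infty$, and that $\int y^{-k}d\mu<\infty$ for some $k>0$.

{\rm(a)} Let the measures $\nu_j$ on $[1,\infty)$ converge vaguely to $\mu$, and suppose that
$$\sup_j\int y^{-k}d\nu_j<\infty,\qquad\sup_jE_{N_j}[\nu_j]\,\sigma<\infty .$$
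Then the ensembles $P_{N_j}[\nu_j]$ are tight. Every limit point is a state for $\mu$ with a finite non-random density $\tau$. If $\tau$ is outside the countable set $\mathcal E$ corresponding to $g=1$, the limit point is the unique ergodic probability state of density $\tau$.

{\rm(b)} For all $t>0$ and $c\ge0$ there is an ergodic probability state with $|E\cN_t-c|\le2+1/\beta$.
\end{thm}

For $\beta=2$ the states can be listed. A nonzero measure $\nu$ with $\int d\nu/(1+y)<\infty$ is the spectral measure of a Krein string, with mass function $\mm$ on an interval $[0,l)$ and fundamental solution $\varphi(r,y)$. The definitions are recalled in \S\ref{strings}. Put
$$M=\mm(l-),\qquad r(u)=\inf\{r\ge0:\mm(r)>u\},$$
and let $\cC$ be the closure of $\{0\}\cup\mm([0,l))$. For $0\le c<M$, let $\PP_c$ be the determinantal process whose kernel with respect to $\nu$ is
\begin{equation}\label{kernel}
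K_c(y,y')=\int_0^c\varphi(r(u),y)\,\varphi(r(u),y')\,du .
\end{equation}
If $\supp\mu$ is itself a configuration, the point mass at it is an ergodic state. We call it the \emph{packed} state.

\begin{thm}\label{det}
Let $\beta=2$, let $\mu$ be arbitrary, and let $g$ be any damping function.

{\rm(a)} For every ergodic state $\B$, the functional $\Psi_g$ is integrable, and $\B_g$ is the determinantal process of an orthogonal projection in $L^2(g\mu)$.

{\rm(b)} Suppose that $\nu=g\mu$ satisfies $\int d\nu/(1+y)<\infty$. Up to constant factors, the ergodic states are exactly the measures
$$\Psi_g^{-1}\,\PP_c,\qquad c\in\cC,\quad c<M,$$
together with the packed state when it exists. These states are pairwise distinct.
\end{thm}

In particular, every infinite ergodic state at $\beta=2$ is determinantal in the same sense as $\B^{(s)}$.

\begin{cor}\label{pickrell}
Let $s\le-1$, $\beta=2$ and $\mu=y^sdy$. For $g$ as in \eqref{bq-g}, the process $\B^{(s)}_g$ of \cite{BQ} is $\PP_c$ for some $c\in\cC$. The ergodic states with $0<\tau<\infty$ are exactly the constant multiples of the dilations of $\B^{(s)}$.
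\end{cor}

\begin{rem}
{\rm Theorem \ref{ordering} is a counterpart, at every temperature, of de Branges' ordering theorem \cite{dB}, which underlies the uniqueness of the string. It also resembles the non-crossing property of minimal configurations in Aubry--Mather theory. Its proof uses neither theory. It rests on the FKG inequality and on the observation that any two configurations have infinitely many tails that are comparable in the sense of weak majorization.

It matters that $w_T$ contains no factor $e^{-\gamma y}$ with $\gamma$ depending on the state. For large $\gamma$, the ensembles $P_1[e^{-\gamma y}dy]$ and $P_2[e^{-y}dy]$ are not comparable. For $\beta\ne2$ we do not obtain an explicit description of the parameter set, and we make no claim about gases on the whole line.}
\end{rem}

\subsection{Organization of the paper}
Section 2 contains inequalities for finite ensembles that are uniform in the background and in the number of particles. In Section 3 we prove Theorems \ref{ordering} and \ref{rigid}. Section 4 treats limits of finite ensembles and proves Theorem \ref{limits}. In Section 5 we take $\beta=2$, identify the kernels, and return to Pickrell measures.

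\section{Preliminary inequalities.}

\subsection{Notation}\label{notation}
Put $Z_N[\nu]=\int\prod_{i<j}(y_j-y_i)_+^\beta\,d\nu^{\otimes N}$ and $Z_0=1$. The ensemble $P_N[\nu]$ is defined when $0<Z_N[\nu]<\infty$. We regard it as a measure on $\Omega$ by setting $y_i=\infty$ for $i>N$, and call it \emph{bounded} if $\nu$ is finite and has bounded support. We write
$$S_f(Y)=\sum_if(y_i),\qquad\xi_Y(z)=\prod_i(1-z/y_i).$$

Weak convergence refers to the metric of $\Omega$. The function $\cN_t$ is continuous on $\Omega$, because $f_t$ is a Lipschitz function of $1/y$. It is increasing with respect to $\preceq$ and increasing in $t$. Also $f_t(y)\ge t/(y+t)$, and $f_t\to1$ uniformly on bounded sets as $t\to\infty$.

By Strassen's theorem \cite{Strassen}, $P\preceq P'$ if and only if $\int F\,dP\le\int F\,dP'$ for all bounded increasing Borel functions $F$. The order on $\Omega$ is closed, so this relation is preserved under weak limits.

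Translating all particles by $1$ multiplies $W_n(a,T)$ by a positive function of $T$ alone. Hence, if $\nu$ is a background that is finite near $0$, the translation identifies the probability states for $\nu$ with those for its translate. It preserves ergodicity.

\subsection{Comparison of finite ensembles}

\begin{lem}\label{compare}
Let $u\ge0$, and assume that the ensembles below are defined.

{\rm(a)} If $u$ is nonincreasing and $N\le N'$, then $P_N[\nu]\preceq P_{N'}[u\nu]$.

{\rm(b)} If $u$ is nondecreasing, then $P_N[u\nu]\preceq P_N[\nu]$.
\end{lem}

\begin{proof}
For $a<a'<b'<b$ we have
$$(b-a')(b'-a)-(b-a)(b'-a')=(a'-a)(b-b')>0 .$$
Consequently each factor $(y_j-y_i)_+^\beta$, and hence their product $p$, satisfies $p(y\vee y')p(y\wedge y')\ge p(y)p(y')$. The FKG inequality for such densities with respect to a product measure \cite{KR} says that any two bounded coordinatewise nondecreasing functions have nonnegative covariance under $P_N[\nu]$. By truncation, one of the two may be merely integrable. The density of $P_N[u\nu]$ with respect to $P_N[\nu]$ is proportional to $\prod u(y_i)$. This gives (b), and (a) for $N=N'$.

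If $N<N'$, condition $P_{N'}[u\nu]$ on the configuration $T$ of its last $N'-N$ particles. The first $N$ particles then have the law $P_N[w_Tu\nu]$, and $w_Tu$ is nonincreasing. Adding $T$ back only increases the configuration.
\end{proof}

\subsection{Christoffel--Uvarov deformations}
Multiplication of the background by $(y+t)^{\pm\beta}$ changes the mean of $\cN_t$ by at most one particle.

\begin{lem}\label{shift}
For a bounded ensemble with $N\ge1$ and for $t>0$,
$$E_N[\nu]\,\cN_t\le1+E_N[(y+t)^\beta\nu]\,\cN_t,\qquad E_N[\nu]\,\cN_t\le1+E_{N-1}[\nu]\,\cN_t .$$
\end{lem}

\begin{proof}
Given $y_1=b$, the remaining particles have the law $P_{N-1}[(y-b)_+^\beta\nu]$. The function $(y-b)_+/(y+t)$ is nondecreasing, so this law is dominated by $P_{N-1}[(y+t)^\beta\nu]$. By Lemma \ref{compare}, the latter is dominated both by $P_N[(y+t)^\beta\nu]$ and by $P_{N-1}[\nu]$. Finally, $f_t(b)\le1$.
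\end{proof}

\begin{prop}\label{concentration}
Inequality \eqref{conc} holds for every bounded ensemble. If bounded ensembles $P_j$ converge weakly to $P$, then $E_j\cN_t\to E_P\cN_t<\infty$, and \eqref{conc} holds for $P$.
\end{prop}

\begin{proof}
The function $\psi(\lambda)=\log_2E_N[\nu]\,2^{\lambda\beta\cN_t}$ is convex, and $\psi'(\lambda)=\beta e(\lambda)$, where
$$e(\lambda)=E_N\Big[\Big(\frac{y+2t}{y+t}\Big)^{\lambda\beta}\nu\Big]\,\cN_t .$$
Lemmas \ref{compare} and \ref{shift} give
\begin{align*}
e(1)&\le E_N[(y+t)^{-\beta}\nu]\,\cN_t\le e(0)+1,\\
e(-1)&\ge E_N[(y+t)^{\beta}\nu]\,\cN_t\ge e(0)-1 .
\end{align*}
By convexity, $\psi(\pm1)\le\pm\beta e(\pm1)\le\pm\beta e(0)+\beta$. This is \eqref{conc}.

If $P_j\to P$, the laws of $\cN_t$ converge. By \eqref{conc} they have uniform exponential tails around their means. The means are therefore bounded, and they converge by uniform integrability. Fatou's lemma gives \eqref{conc} for $P$.
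\end{proof}

\section{Ergodic States as Limits of Finite Ensembles.}

\subsection{Conditional measures}
Let $P$ be a probability state for a background $\nu$ that is finite near $0$. Write $T_n=(y_{n+1},y_{n+2},\dots)$. By \eqref{dlr}, the conditional law of the first $n\wedge|Y|$ particles given $\cF_n$ is
$$Q_n(Y)=P_{n\wedge|Y|}[w_{T_n}\nu].$$
In particular, this ensemble is defined for almost every $Y$.

\begin{lem}\label{approx}
If $P$ is ergodic, then $Q_n(Y)\to P$ weakly for $P$-almost every $Y$. Consequently $P$ is a weak limit of bounded ensembles $P_{N_n}[u_n\nu]$, where $0\le u_n\le1$ and $u_n\to1$ uniformly on bounded sets.
\end{lem}

\begin{proof}
Let $F$ be bounded and Lipschitz on $\Omega$. By the reverse martingale theorem and ergodicity, $E[F\,|\,\cF_n]\to EF$ almost surely. Deleting the tail $T_n$ moves a configuration by the distance $\sigma(T_n)$, which tends to $0$. Hence $\int F\,dQ_n(Y)\to EF$ almost surely. A countable family of such $F$ determines weak convergence.

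If $|Y|=\infty$ almost surely, take $u_n=w_{T_n}$ for a typical $Y$, and note that $w_{T_n}(y)\ge(1-y\sigma(T_n))_+^\beta$. Otherwise $P=P_N[\nu]$ for some $N$, and we take $u_n=1_{(0,n]}$.
\end{proof}

\subsection{The ordering theorem}
Call an index $n$ \emph{favourable} for an ordered pair $(Y,Y')$ if $n\wedge|Y|\le n\wedge|Y'|$ and
\begin{equation}\label{major}
\sum_{i=n+1}^{p}\frac1{y_i}\le\sum_{i=n+1}^{p}\frac1{y'_i}\qquad\text{for all }p>n .
\end{equation}

\begin{lem}\label{favourable}
For any $Y,Y'\in\Omega$, at least one of the pairs $(Y,Y')$, $(Y',Y)$ has infinitely many favourable indices.
\end{lem}

\begin{proof}
If $|Y|<\infty$ and $|Y|\le|Y'|$, every $n\ge|Y|$ is favourable for $(Y,Y')$. By symmetry, we may therefore assume that both configurations are infinite. The numbers
$$D_n=\sum_{i>n}\Big(\frac1{y_i'}-\frac1{y_i}\Big)$$
tend to zero. So, for every $n_0$, the supremum of $|D_n|$ over $n\ge n_0$ is attained at some $n$. If $D_n\ge0$, then $D_n-D_p\ge0$ for all $p>n$, which is \eqref{major}. If $D_n\le0$, then $n$ is favourable for $(Y',Y)$ in the same way.
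\end{proof}

\begin{lem}\label{field}
If $n$ is favourable for $(Y,Y')$, then $Q_n(Y)\preceq Q_n(Y')$ whenever both ensembles are defined.
\end{lem}

\begin{proof}
By Lemma \ref{compare}(a), it suffices to show that $w_{T_n'}=u\,w_{T_n}$ with a nonincreasing $u$. Put $x_k=1/y_{n+k}$ and $x_k'=1/y'_{n+k}$. By \eqref{major}, $x_1\le x_1'$. We set $u(y)=0$ for $y\ge1/x_1'$. For $0<y<1/x_1'$ both weights are positive, and
$$\frac{d}{dy}\log\frac{w_{T_n'}(y)}{w_{T_n}(y)}=-\beta\sum_k\big(h(x_k')-h(x_k)\big),\qquad h(x)=\frac{x}{1-yx}.$$
The function $h$ is increasing and convex on $[0,x_1']$. As in the classical majorization inequality,
$$\sum_k\big(h(x_k')-h(x_k)\big)\ge\sum_kh'(x_k)(x_k'-x_k)\ge0 .$$
The last step is summation by parts: the numbers $h'(x_k)$ are positive and nonincreasing in $k$, and the partial sums of $x_k'-x_k$ are nonnegative.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ordering}]
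Let $\mathcal D\subset\Omega\times\Omega$ be the Borel set of pairs with infinitely many favourable indices. By Lemma \ref{favourable}, after interchanging the states if necessary, $(\B\otimes\B')(\mathcal D)>0$. This choice does not involve $g$.

Let $g$ make both states finite. Since $\Psi_g>0$, the set $\mathcal D$ has positive measure for $\B_g\otimes\B_g'$ as well. Apply Lemma \ref{approx} with $\nu=g\mu$. We obtain a pair $(Y,Y')\in\mathcal D$ such that $Q_n(Y)\to\B_g$ and $Q_n(Y')\to\B_g'$. By Lemma \ref{field}, $Q_n(Y)\preceq Q_n(Y')$ for infinitely many $n$. Hence $\B_g\preceq\B'_g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{one-parameter}]
In a coupling with $Y\preceq Y'$, equality of the expectations of $e^{-\sigma}$ forces $Y=Y'$ almost surely. Thus $\B\mapsto\int e^{-\sigma}d\B_g$ is strictly decreasing on the totally ordered set of states under consideration. The density is nondecreasing on this set. To each density shared by two different states, assign the open interval between their two parameters. Different densities receive disjoint intervals, so there are at most countably many of them.
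\end{proof}

\subsection{Rigidity}
We use the method of linear statistics of Ghosh and Peres \cite{GP}. An \emph{averaging sequence} for $P$ is a sequence of functions $\phi_k$ such that $\phi_k$ is a finite convex combination of the $f_t$ with $t\ge k$, and $\Var_PS_{\phi_k}\to0$. For such a sequence, $\phi_k\to1$ uniformly on bounded sets.

\begin{prop}\label{averaging}
An ergodic probability state for a background that is finite near $0$ satisfies \eqref{conc} and has an averaging sequence.
\end{prop}

\begin{proof}
Inequality \eqref{conc} follows from Lemma \ref{approx} and Proposition \ref{concentration}. Hence the variables $\cN_t-E\cN_t$ are bounded in $L^2$, and they converge weakly along some sequence $t\to\infty$. By Mazur's lemma, there are convex combinations $\phi_k$ of the required form such that $S_{\phi_k}-ES_{\phi_k}$ converges in $L^2$ and almost surely. The limit $\Lambda$ has mean zero. Define it everywhere as the upper limit. Then, for every $n$,
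$$\Lambda=n\wedge|Y|+\limsup_k\big(S_{\phi_k}(T_n)-ES_{\phi_k}\big).$$
Thus $\Lambda$ is measurable with respect to every $\cF_n$. By ergodicity, $\Lambda=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Apply Proposition \ref{averaging} to $\B_g$. Along a subsequence, $S_{\phi_k}-ES_{\phi_k}\to0$ almost surely. The number of particles in a bounded Borel set $B$ is then almost surely equal to
$$\lim_k\big(ES_{\phi_k}-S_{\phi_k1_{B^c}}\big),$$
which depends only on the particles outside $B$. The measures $\B$ and $\B_g$ have the same null sets.
\end{proof}

\section{Scaling Limits of Finite Ensembles.}

In this section all backgrounds are supported in $[1,\infty)$.

\subsection{The Christoffel function}
For a bounded ensemble with $N\ge1$ put
$$\kappa=Z_{N-1}[y^\beta\nu]/Z_N[\nu],$$
and put $\kappa=0$ if $N=0$. When $\beta=2$, this is the Christoffel--Darboux kernel at $(0,0)$. Singling out one particle in the density, we get, for Borel $G\ge0$,
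\begin{equation}\label{campbell}
E_N[\nu]\sum_iG(y_i,Y\setminus y_i)=\kappa\,E_{N-1}[y^\beta\nu]\int G(a,Y)\,|\xi_Y(a)|^\beta\,\nu(da).
\end{equation}

Below, $P_j=P_{N_j}[\nu_j]$ are bounded ensembles, $\kappa_j$ are the corresponding numbers, and $\nu_j\to\mu$ vaguely on $[1,\infty)$.

\begin{lem}\label{kappa}
If $\sum_{y\in\supp\mu}1/y=\infty$ and $\sup_jE_j\sigma<\infty$, then $\sup_j\kappa_j<\infty$.
\end{lem}

\begin{proof}
Take $R>2\sup_jE_j\sigma$. By Lemma \ref{compare}, $P_{N_j-1}[y^\beta\nu_j]\preceq P_j$. Hence $\sigma\le R$ with probability at least $1/2$ under the former ensemble. Choose a finite set $U\subset\supp\mu$ with $\sum_{y\in U}1/y>R$. Choose a continuous function $0\le\phi\le1$ that is positive on $U$ and supported in an interval $[1,L]$.

The polynomials $\xi_Y$ with $\sigma(Y)\le R$ satisfy $|\xi_Y(z)|\le e^{R|z|}$ and $\xi_Y(0)=1$. They form a normal family. By Hurwitz's theorem, the reciprocals of the zeros of any limit function have sum at most $R$, so no limit function vanishes on all of $U$. By compactness and vague convergence, there is $\delta>0$ such that $\int\phi|\xi_Y|^\beta d\nu_j\ge\delta$ for all large $j$ and all finite $Y$ with $\sigma(Y)\le R$.

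Apply \eqref{campbell} with $G(a,Y)=\phi(a)/(1+\#\{i:y_i\le L\})$. The left side is at most $1$, and $\#\{i:y_i\le L\}\le L\sigma(Y)$. Hence $\kappa_j\le2(1+LR)/\delta$ for large $j$.
\end{proof}

\subsection{Compactness}
The first step of the next proof adapts the argument behind Krein's theorem on entire functions whose reciprocals are sums of simple fractions.

\begin{prop}\label{compact}
Assume that $\sup_j\kappa_j<\infty$ and that $\sup_j\int y^{-k}d\nu_j<\infty$ for some $k>0$. Then the sequence $P_j$ is tight. Every limit point is a state for $\mu$, under which $\inf_iy_i/i^2>0$ almost surely.
\end{prop}

\begin{proof}
Put $\ell_i=\prod_{p\ne i}(1-y_i/y_p)^{-1}$. In \eqref{campbell} take $G(a,Y)=\phi(a)|\xi_Y(a)|^{-\beta}$ where $\xi_Y(a)\ne0$, and $G=0$ elsewhere. For Borel $\phi\ge0$ this gives
\begin{equation}\label{lagrange}
E_j\sum_i\phi(y_i)|\ell_i|^\beta\le\kappa_j\int\phi\,d\nu_j .
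\end{equation}

\emph{Step 1. Tightness.} By \eqref{lagrange}, the variable $A=\sum_iy_i^{-k}|\ell_i|^\beta$ has expectations bounded uniformly in $j$. The sets $\{Y:y_i\ge c\,i^2\text{ for all }i\}$, $c>0$, are compact in $\Omega$. It therefore suffices to prove a deterministic statement: if a finite configuration of distinct points satisfies $A\le A_0$, then $y_i\ge c\,i^2$, where $c>0$ depends only on $A_0,k,\beta$. This will also prove the last assertion of the proposition.

Fix an integer $q\ge k/\beta+2$, and let $\Pi(z)=\prod_{r=1}^q(z+r)$ and $\xi=\xi_Y$. We have
$$\frac1{\xi(z)\Pi(z)}=\sum_i\frac{\ell_i\,y_i}{\Pi(y_i)(y_i-z)}+\sum_{r=1}^q\frac1{\xi(-r)\Pi'(-r)(z+r)} .$$
Here $\xi(-r)\ge1$, and $|\ell_i|y_i/\Pi(y_i)\le A_0^{1/\beta}/y_i$. Put $z=1-\zeta^2$ with $\operatorname{Re}\zeta\ge1/2$. For $y\ge1$,
$$|y-z|=\big|\zeta+\mathrm i\sqrt{y-1}\big|\cdot\big|\zeta-\mathrm i\sqrt{y-1}\big|\ge1/4 .$$
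Multiplying the expansion by $\Pi(z)$, we find that
$$|\xi(1-\zeta^2)|^{-1}\le C\,|2\zeta|^{2q}\,(1+A_0^{1/\beta}\sigma),$$
where $C\ge1$ depends only on $q$. Hence
$$v(\zeta)=\log|\xi(1-\zeta^2)|+2q\log|2\zeta|+\log\big(C(1+A_0^{1/\beta}\sigma)\big)$$
is a nonnegative harmonic function in the half-plane $\operatorname{Re}\zeta>1/2$. Harnack's inequality gives $v(\zeta)\le(2\zeta-1)v(1)$ for real $\zeta\ge1$. Since $\xi(0)=1$, we obtain
\begin{equation}\label{harnack}
\log\xi(-t)\le2\sqrt{1+t}\;\log\big(4^qC(1+A_0^{1/\beta}\sigma)\big),\qquad t\ge0 .
\end{equation}
At $t=1$ the left side is at least $\sigma\log2$. Thus $\sigma$ is bounded in terms of $A_0,k,\beta$. At $t=y_i$ the left side is at least $i\log2$, and \eqref{harnack} now gives $y_i\ge c\,i^2$.

\emph{Step 2. Location of the particles.} Pass to a subsequence with $P_j\to P$. For continuous $\phi\ge0$ with compact support, the sum in \eqref{lagrange} is lower semicontinuous on $\Omega$, provided we set $|\ell_i|=\infty$ at a multiple particle. Therefore
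$$E_P\sum_i\phi(y_i)|\ell_i|^\beta\le\sup_j\kappa_j\int\phi\,d\mu .$$
Since $|\ell_i|>0$ always, the particles are $P$-almost surely distinct and lie in $\supp\mu$.

\emph{Step 3. The equations.} Fix $n$, and write $Y=(a,T)$ on $\{|Y|\ge n\}$. The measure
$$W_n(b,T)\,\nu_j^{\otimes n}(db)\,P_j(da\,dT)$$
is symmetric under the interchange of $a$ and $b$. The function $W_n$ is continuous, and it is bounded when $b$ is bounded. We test against bounded continuous functions that vanish when $a$ or $b$ lies outside a compact set, and let $j\to\infty$. This shows that $W_n(b,T)\,\mu^{\otimes n}(db)\,P(da\,dT)$ is symmetric as well.

Choose a continuous $h>0$ that decays so fast that
$$Z(T)=\int h(b)W_n(b,T)\,\mu^{\otimes n}(db)$$
is bounded. By Step 2, $Z(T)>0$ almost surely on $\{|Y|\ge n\}$. Apply the symmetry to the function $F(a,T)h(b)/Z(T)$, with $F\ge0$ arbitrary. This gives \eqref{dlr} with
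\[\rho_n(dT)=Z(T)^{-1}\int h(a)\,P(da\,dT).\qedhere\]
\end{proof}

\subsection{Proof of Theorem \ref{limits}}
(a) Restrict $\nu_j$ to a sufficiently long bounded interval. This changes the ensemble, in total variation, and the mean of $\sigma$ by arbitrarily small amounts. We may thus assume that the ensembles are bounded. By Lemma \ref{kappa} and Proposition \ref{compact}, they are tight, and every limit point $P$ is a state with $\inf_iy_i/i^2>0$. The last property implies $\tau<\infty$.

By Proposition \ref{concentration} and the Borel--Cantelli lemma, we have $\cN_t-E_P\cN_t=O(t^{1/4})$ almost surely along integers $t$. Since $\cN_t$ is monotone in $t$, the density is non-random. Almost all ergodic components of $P$ have this density. If it lies outside $\mathcal E$, they coincide.

(b) Let $\nu_j=1_{[1,j]}\mu$. The sequence $N\mapsto E_N[\nu_j]\,\cN_t$ starts at zero, and its increments are at most $1$ by Lemma \ref{shift}. For large $j$ it reaches values above $c$. Indeed, if $\supp\nu_j$ is infinite, use $\cN_t\ge Nf_t(j)$. Otherwise, put a particle at every atom and use $\sum_{y\in\supp\mu}f_t(y)=\infty$. So we can choose $N_j$ with $|E_{N_j}[\nu_j]\,\cN_t-c|\le1$.

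The means of $\sigma$ are then bounded. By (a) and Proposition \ref{concentration}, a limit point $P$ is a state that satisfies \eqref{conc} and $|E_P\cN_t-c|\le1$. By Jensen's inequality, the average of $2^{\beta|E_{P'}\cN_t-E_P\cN_t|}$ over the ergodic components $P'$ of $P$ is at most $2^{\beta+1}$. Hence some component satisfies $|E_{P'}\cN_t-E_P\cN_t|\le1+1/\beta$. \qed

\section{Explicit Kernels for $\beta=2$.}

From now on $\beta=2$. When we apply Sections 2--4 to a background that is finite near $0$, we first translate it by $1$, as in \S\ref{notation}. Weak convergence, $\sigma$, $\cN_t$ and averaging sequences are understood in the translated coordinates.

\subsection{The determinantal structure}
The ensemble $P_N[\nu]$ is determinantal. Its kernel with respect to $\nu$ is the Christoffel--Darboux kernel $K$, and Heine's formula gives
\begin{equation}\label{heine}
K(z,\bar z)=\frac{Z_{N-1}[|y-z|^2\nu]}{Z_N[\nu]}=\kappa\,E_{N-1}[y^2\nu]\,|\xi_Y(z)|^2,\qquad z\in\C .
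\end{equation}
For any determinantal process with a Hermitian kernel $0\le K\le1$, Hadamard's inequality implies
\begin{equation}\label{hadamard}
E\prod_i(1+\phi(y_i))\le\exp(ES_\phi),\qquad\phi\ge0 .
\end{equation}
It also shows that Laplace functionals converge when the kernels and the densities of the backgrounds converge uniformly on bounded sets.

\begin{lem}\label{projection}
Let $P$ be determinantal with a Hermitian kernel $0\le K\le1$, and assume that $P$ satisfies \eqref{conc}. Then $K$ is a projection if and only if $P$ has an averaging sequence.
\end{lem}

\begin{proof}
For bounded $f\ge0$ with $ES_f<\infty$ we have
$$\Var S_f=\tr\big(f(K-K^2)f\big)+\tfrac12\big\|[f,K]\big\|^2_{HS}.$$
If there is an averaging sequence, Fatou's lemma gives $\tr(K-K^2)=0$.

Conversely, let $K=K^2$. By \eqref{conc}, the commutators $[f_t,K]$ are bounded in the Hilbert--Schmidt norm. They tend to zero in the strong operator topology as $t\to\infty$, and hence weakly in the Hilbert--Schmidt class. Mazur's lemma gives an averaging sequence.
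\end{proof}

\begin{proof}[Proof of Theorem \ref{det}(a)]
First assume that $\Psi_g$ is integrable. Put $\nu=g\mu$ and $P=\B_g$. Let $K^{(n)}$ be the Christoffel--Darboux kernels of the ensembles $P_{N_n}[u_n\nu]$ of Lemma \ref{approx}. By Proposition \ref{concentration}, the means $E_n\sigma$ are bounded.

Suppose that $\sum_{y\in\supp\nu}1/y=\infty$ in the translated coordinates. By Lemma \ref{kappa}, the numbers $\kappa_n$ are bounded. Using \eqref{heine}, Lemma \ref{compare} and \eqref{hadamard}, we obtain
$$K^{(n)}(z,\bar z)\le\kappa_nE_n\prod_i\Big(1+\frac{|z|}{y_i}\Big)^2\le\kappa_n\exp\big((2|z|+|z|^2)E_n\sigma\big).$$
By the Cauchy--Schwarz inequality, the kernels form a normal family on $\C^2$. A subsequence converges locally uniformly to an entire kernel $K$.

In the remaining case, $\supp\nu$ has finitely many points in each bounded set. The kernels, written as matrices on $\ell^2(\supp\nu)$, have entries bounded by $1$, so a subsequence converges entrywise.

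In both cases $P$ is determinantal with a kernel $0\le K\le1$ that is bounded on bounded subsets of the support. By Proposition \ref{averaging} and Lemma \ref{projection}, $K$ is a projection.

Now let $g$ be any damping function, and let $g_0$ be one that makes $\B$ finite. The preceding argument applies to $P=\B_{gg_0}$. Let $K$ be its kernel with respect to $gg_0\mu$. The integral $\int\Psi_g\,d\B$ is a constant multiple of
$$E_P\Psi_{g_0}^{-1}\le\exp\int(1-g_0(y))\,K(y,y)\,g(y)\,\mu(dy).$$
The last integral converges over bounded sets, since $K$ is bounded there. It converges at infinity because $1-g_0=O(g_0/y)$ and $E_P\cN_1<\infty$. Thus $\Psi_g$ is integrable.
\end{proof}

\subsection{Krein strings}\label{strings}
A \emph{string} is a nondecreasing right-continuous function $\mm:[0,l)\to[0,\infty)$, where $0<l\le\infty$, such that $\mm(r)>0$ for $r>0$. It is extended by $0$ for $r<0$ and by $\infty$ for $r\ge l$. Its fundamental solution $\varphi$ and its spectral measure $\nu$ are defined by
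\begin{gather*}
\varphi(r,z)=1-z\int_{[0,r]}(r-r')\varphi(r',z)\,d\mm(r'),\\
\int_0^l\frac{dr}{\varphi(r,-t)^2}=\int\frac{\nu(dy)}{y+t},\qquad t>0 .
\end{gather*}
We use three classical results; see \cite{KK,DM,KW}, and \cite{Kas} for the second.
\begin{enumerate}
\item[(K1)] Every nonzero measure $\nu$ on $[0,\infty)$ with $\int d\nu/(1+y)<\infty$ is the spectral measure of a unique string. The transform $f\mapsto\int f(r)\varphi(r,\cdot)\,d\mm(r)$ is unitary from $L^2([0,l),d\mm)$ onto $L^2(\nu)$.
\item[(K2)] If $\int d\nu_j/(y+t)\to\int d\nu/(y+t)$ for all $t>0$, then $\mm_j\to\mm$ at the continuity points of $\mm$.
\item[(K3)] If $\nu$ has bounded support, then $d\mm$ on $[0,l)$ consists of a finite or infinite sequence of atoms $0=r_0<r_1<\cdots$. The function $\varphi(r_i,\cdot)$ is an orthogonal polynomial of degree $i$ for $\nu$.
\end{enumerate}

Under the transform in (K1), the operator \eqref{kernel} becomes multiplication by the fraction of the mass at $r$ that lies within the first $c$ units of mass. Hence the operators $K_c$ increase strictly with $c$, and they tend strongly to the identity as $c\uparrow M$. Moreover, $K_c$ is a projection exactly when $c\in\cC$. In the situation of (K3), the $N$-th Christoffel--Darboux kernel is given by \eqref{kernel}, with $c$ equal to the total mass of the first $N$ atoms.

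\begin{lem}\label{string-limit}
Let $\nu$ be a nonzero measure on $(0,\infty)$ with $\int d\nu/(1+y)<\infty$. Let $P_j=P_{N_j}[u_j\nu]$ be bounded ensembles, where $0\le u_j\le1$ and $u_j\to1$ uniformly on bounded sets. Let $c_j$ be the mass of the first $N_j$ atoms of the string of $u_j\nu$, and assume that $c_j\to c\in[0,\infty]$.

{\rm(a)} If $c<M$, then $P_j\to\PP_c$. The limit is a state for $\nu$, satisfies \eqref{conc}, and has finite density.

{\rm(b)} If $c\ge M$, then $\liminf_jE_jS_f\ge\tr f$ for all bounded Borel $f\ge0$. Here $\tr f\in[0,\infty]$ is the trace of multiplication by $f$ in $L^2(\nu)$.
\end{lem}

\begin{proof}
By dominated convergence and (K2), the strings $\mm_j$ of $u_j\nu$ converge to $\mm$. Their inverse functions $r_j(u)$ converge to $r(u)$ for almost all $u<M$, boundedly on compact subintervals of $[0,M)$. The function $\Phi(u,z)=\varphi(r(u),z)$ solves the Volterra equation
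$$\Phi(u,z)=1-z\int_0^u(r(u)-r(v))\Phi(v,z)\,dv .$$
Iterating this equation and using dominated convergence, we see that $K^{(j)}_{c_j'}\to K_{c'}$ locally uniformly on $\C^2$ whenever $c_j'\to c'<M$.

In case (a), the Laplace functionals of $P_j$ therefore converge to that of $\PP_c$. After the translation, $\kappa_j=K^{(j)}_{c_j}(-1,-1)$, which is bounded. Propositions \ref{compact} and \ref{concentration} give the assertions.

In case (b), for every $c'<M$ we eventually have $K^{(j)}_{c_j}(y,y)\ge K^{(j)}_{c'}(y,y)$. By Fatou's lemma, $\liminf E_jS_f\ge\tr(\sqrt fK_{c'}\sqrt f)$. Now let $c'\uparrow M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}(b)]
By part (a), it suffices to list the ergodic probability states for $\nu$.

\emph{Every ergodic state is on the list.} Let $P$ be ergodic. Apply Lemma \ref{string-limit} to a subsequence of the ensembles of Lemma \ref{approx}. If $c<M$, then $P=\PP_c$. By Proposition \ref{averaging} and Lemma \ref{projection}, $K_c$ is a projection, so $c\in\cC$.

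If $c\ge M$, then $\tr f_1\le E_P\cN_1<\infty$ by Proposition \ref{concentration}. Hence $\nu$ is purely atomic, and its atoms form a configuration. The particles of a state occupy distinct atoms, so $\cN_1\le\tr f_1$ almost surely. Equality must hold, and $P$ is the packed state. Its kernel is the identity operator.

\emph{Every measure on the list is a state.} Let $c\in\cC$, $c<M$, and take $u_j=1_{(0,j]}$. By right-continuity, the values of $\mm$ at its continuity points, together with $0$, are dense in $\cC$. By (K2), (K3) and a diagonal argument, we can choose $N_j$ so that $c_j\to c$. By Lemma \ref{string-limit}(a), $\PP_c$ is a state.

\emph{These states are distinct and ergodic.} The kernels on the list are strictly nested projections, so the processes have different intensities. By Lemma \ref{projection}, $\PP_c$ has an averaging sequence $\phi_k$. All its ergodic components are on the list. Let $\pi$ be the distribution of their kernels. The variance of $S_{\phi_k}$ is at least the variance of its conditional mean, so
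$$\Var_{\PP_c}S_{\phi_k}\ge\frac12\iint\big(\tr\phi_k(K-K')\big)^2\,\pi(dK)\,\pi(dK').$$
If $K\ne K'$, then one of the operators $\pm(K-K')$ is a nonzero projection. Fatou's lemma then gives $\liminf_k|\tr\phi_k(K-K')|\ge1$. Since the left side tends to zero, a second application of Fatou's lemma shows that $\pi$ is a point mass.
\end{proof}

\subsection{Infinite Pickrell measures}

\begin{proof}[Proof of Corollary \ref{pickrell}]
The function \eqref{bq-g} is a damping function, and
$$\nu=g\mu=y^{s+m}\prod_{j=1}^m(y+v_j)^{-1}dy$$
satisfies $\int d\nu/(1+y)<\infty$. By \cite[Theorem 1.1 and \S3, case II]{BQ}, the ensembles $P_n[1_{(0,4n^2)}\nu]$ converge, as point processes on $(0,\infty)$, to $\B^{(s)}_g$, and this process is determinantal with a projection kernel.

Apply Lemma \ref{string-limit} to a subsequence. In case (b), the mean number of particles in $[1,2]$ would tend to infinity. Its variance is at most its mean, so the number itself would tend to infinity in probability. This contradicts convergence. Hence $\B_g^{(s)}=\PP_c$ with $c<M$, and the density is finite. Lemma \ref{projection}, applied first to the known projection kernel and then to $K_c$, shows that $c\in\cC$. Thus $\B^{(s)}$ is an ergodic state.

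By Lemma \ref{compare}, our ensembles dominate $P_n[1_{(0,4n^2)}y^{s+m}dy]$. Consequently $\B_g^{(s)}$ dominates the Bessel process with parameter $s+m$. For the latter, the number of particles in $(0,t]$ has mean asymptotic to $\sqrt t/\pi$, and its variance is at most its mean. Therefore the density of $\B^{(s)}$ is positive.

The dilation $y\mapsto\lambda y$ multiplies $\mu$ by a constant. It thus permutes the ergodic states, and it divides their densities by $\sqrt\lambda$. So the dilations of $\B^{(s)}$ realize every density in $(0,\infty)$. By Theorem \ref{det}(a) and Corollary \ref{one-parameter}, at most countably many densities are shared by two non-proportional ergodic states. The set of these densities is invariant under dilations, so it does not meet $(0,\infty)$.
\end{proof}

\end{document}
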